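\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Anti-concentration applied to quantum transport: diffusive upper bounds for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=\Delta+V$ be the Anderson model on $\Z^d$, and let
$$M(t)=\E\sum_{x\in\Z^d}|x|^2\,|e^{-itH}(x,0)|^2$$
be its \emph{mean square displacement}. When the potential is uniform on an interval, we prove that $M(t)=O(t^{1+\kappa})$ for every $\kappa>0$, in every dimension and at every positive disorder. Transport is therefore never ballistic, and its exponent is at most the diffusive one. This is the upper half of the quantum diffusion conjecture, up to the factor $t^\kappa$. The result extends to a class of compactly supported densities. For a Cauchy potential of scale $\lambda$, we prove $M(t)\le 4dt/\lambda$ at all times.
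\end{abstract}

\maketitle

\section{Introduction}
Let $\Delta$ be the adjacency operator of $\Z^d$, let $(V_x)_{x\in\Z^d}$ be i.i.d.\ real random variables, and set $H=\Delta+V$. For $t,\eta>0$ and $E\in\R$, the \emph{mean square displacement} and the \emph{conductivity} are
$$M(t)=\E\sum_x|x|^2|e^{-itH}(x,0)|^2,\qquad
\sigma(E,\eta)=\eta^2\,\E\sum_x|x|^2|(H-E-i\eta)^{-1}(x,0)|^2 .$$
The ballistic bound $M(t)\le 2dt^2$ always holds, with equality for $V=0$. The quantum diffusion conjecture, Problem 3 in Simon's list \cite{Si00}, predicts linear growth for a weak uniform potential in dimension $d\ge3$. It contains two assertions: the particle spreads at least diffusively, and it spreads at most diffusively. This paper is about the second.

\subsection{Previous work}
In dimension one, and at large disorder in any dimension, $M$ is bounded because of localization; see \cite{FS,AM,AW}. Simon \cite{Si90} showed that pure point spectrum implies $M(t)=o(t^2)$. A recent preprint \cite{OAI} proves pure point spectrum for $d=2$ and every uniform potential, so Simon's theorem gives $o(t^2)$ in that case.

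For a potential of small strength $\lambda$, Erd\H{o}s, Salmhofer and Yau \cite{ESY} derived diffusion up to times $\lambda^{-2-c}$. Black, Drogin and Hern\'andez \cite{BDH} found a resolvent approach to this regime. These theorems do not allow $t\to\infty$ at fixed $\lambda$. Diffusion for all times is known for potentials that fluctuate in time \cite{KS}. For the static model with $d\ge3$ and fixed weak disorder, we know of no earlier improvement of the ballistic bound as $t\to\infty$, even to $o(t^2)$. For Cauchy potentials, Lloyd \cite{Ll} computed the mean of the resolvent, but his computation does not apply to its squared modulus.

\subsection{Our project}
Galligo, Najnudel and Vu \cite{GNV} compare a polynomial with its randomized derivative. In their matrix model, this operation deletes one row and one column. They freeze all random variables but one and note that the relevant ratio is affine in the remaining variable. By anti-concentration the ratio is rarely small, and the estimate can be repeated over many deletions. We apply this idea to the sites of the lattice; Lemma~\ref{lem:prop} is its direct counterpart. The argument runs as follows.
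\begin{itemize}
\item We let the absorption $\eta$ depend on the site. The resolvent is then affine in $g=(\zeta_x-\Sigma)^{-1}$, where $\zeta_x$ is the complex potential at $x$ and $\Sigma$ does not depend on $\zeta_x$.
\item The conductivity is quadratic in $g$. Since $H$ is real, the quadratic term is nonpositive. This settles the Cauchy case.
\item In general, adding absorption at $x$ can lower the mean conductivity only through the average of $g^2$ over $V_x$. This average is much smaller than that of $|g|^2$ if $x$ is the centre of a sharp resonance.
\item Sharp resonances occur with positive density, however weak the disorder. We place most of the absorption on them.
\item Anti-concentration shows that the wave cannot avoid these resonances. This gives a differential inequality in $\eta$.
\end{itemize}
We also use Wegner's averaging \cite{We}, weak $L^1$ resolvent bounds as in \cite{AM}, and Avila's construction of thin spectra \cite{Av}, which was applied to separable potentials in \cite{DFG}. Attaching a reservoir to a site is a standard device in physics \cite{Bu}.

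\subsection{Organisation of the paper}
Section~\ref{sec:rel} collects the identities we need, and Section~\ref{sec:res} states the results. Section~\ref{sec:cauchy} proves the one-site formula and treats Cauchy potentials. Section~\ref{sec:bdd} treats bounded potentials.

\section{Relation with conductance and rank-one perturbations}\label{sec:rel}
We write $e_x$ for the basis vectors, and distances are graph distances. We use the Combes--Thomas estimate \cite{AW}: if $z$ is at distance at least $c>0$ from the spectrum of $\Delta+V$, the entries of $(\Delta+V-z)^{-1}$ decay exponentially, with constants depending only on $c$ and $d$.

\subsection{The current correlation measure}
Let $X_k$ be the position operators, $J_k=[X_k,\Delta]$, and $\mathcal T(\cdot)=\E\langle e_0,\cdot\,e_0\rangle$. The functional $\mathcal T$ is a trace on covariant operators. There is a positive measure $m$ on $\R^2$, of mass $2d$, with
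$\int f_1(E_1)f_2(E_2)\,dm=\sum_k\mathcal T(f_1(H)J_kf_2(H)J_k^*)$; see \cite{BES,KLM}. Put $\omega=E_1-E_2$. Duhamel's formula and the resolvent identity give
$$M(t)=\int\frac{4\sin^2(\omega t/2)}{\omega^2}\,dm,\qquad
\sigma(E,\eta)=\int\prod_{j=1}^2\frac{\eta}{(E_j-E)^2+\eta^2}\,dm .$$
In particular $\sigma\le2d/\eta^2$, and
\begin{equation}\label{eq:sum}
\int_\R\sigma(E,\eta)\,dE=\int\frac{2\pi\eta}{\omega^2+4\eta^2}\,dm\le\frac{\pi d}{\eta}.
\end{equation}
The integrand in $M(t)$ is at most $8/(\omega^2+4t^{-2})$, so
\begin{equation}\label{eq:M}
M(t)\le\frac{4t}{\pi}\int_\R\sigma(E,1/t)\,dE .
\end{equation}
If the almost sure spectrum is an interval $S$, then also
\begin{equation}\label{eq:MS}
M(t)\le Ct\int_S\sigma(E,1/t)\,dE\qquad(t\ge1).
\end{equation}
To see this, keep only the energies $E\in S$ with $|E-E_1|\le1/t$.

\subsection{Site-dependent absorption}
We now work on the torus $(\Z/n\Z)^d$. We replace the position by
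$$X_x=\frac n{2\pi}\Big(\cos\frac{2\pi x_j}n,\ \sin\frac{2\pi x_j}n\Big)_{1\le j\le d}\in\R^{2d},$$
and let $J_k$ be the commutator of its $k$-th component with $\Delta$. Each $J_k$ is real and antisymmetric. Given $\Gamma_x>0$, set
$$\zeta=V-i\Gamma,\qquad G=(\Delta+\zeta-E)^{-1},\qquad A=\Im G=G\Gamma G^*=G^*\Gamma G .$$
The matrix $G$ is symmetric, so $A$ is real and positive definite. Define
$$D_x=\sum_w\Gamma_w|X_w-X_x|^2|G_{wx}|^2,\qquad F=\sum_x\Gamma_xD_x .$$
The commutator of the $k$-th component of $X$ with $G$ is $-GJ_kG$. Hence
\begin{equation}\label{eq:F}
F=\sum_k\tr(AJ_kAJ_k^T)\le 2dn^d(\min\Gamma)^{-2}.
\end{equation}
For $\Gamma\equiv\eta$, the Combes--Thomas estimate gives $n^{-d}\E F\to\sigma(E,\eta)$ as $n\to\infty$.

We have $A^{-1}=\Gamma+(H-E)\Gamma^{-1}(H-E)$, and the trace in \eqref{eq:F} is increasing in $A\ge0$. It follows that
\begin{equation}\label{eq:comp}
\eta\le\Gamma\le(K+1)\eta\quad\Longrightarrow\quad F(V-i\eta)\le(K+1)^2F(V-i\Gamma).
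\end{equation}

\subsection{Deleting a site}
Let $G^{(x)}$ be the resolvent with the site $x$ deleted, extended by zero. Schur's formula reads
\begin{equation}\label{eq:schur}
G=G^{(x)}+g\,uu^T,\qquad g=G_{xx}=\frac1{\zeta_x-\Sigma},
\end{equation}
where $u=e_x-G^{(x)}\Delta e_x$ and $\Sigma=\Sigma_x=E+\sum_{b,b'\sim x}G^{(x)}_{bb'}$. Neither $u$ nor $\Sigma$ depends on $\zeta_x$, and $\Im\Sigma\ge0$. As a function of $\zeta_x$,
$$D_x(\zeta_x)=\frac{s}{|\zeta_x-\Sigma|^2},\qquad s=\sum_{w\ne x}\Gamma_w|X_w-X_x|^2|u_w|^2 .$$
We will also need
\begin{equation}\label{eq:ward}
\Gamma_x\sum_w\Gamma_w|G_{wx}|^2=\Gamma_xA_{xx}\le1,\qquad \Gamma_x|G_{bx}|^2\le A_{bb},
\end{equation}
and the following consequence of \eqref{eq:schur}:
\begin{equation}\label{eq:off}
G_{xb}^2=G_{xx}\big(G_{bb}-G^{(x)}_{bb}\big).
\end{equation}

\section{Statements of our results}\label{sec:res}
The dimension $d\ge1$ is arbitrary throughout. We begin with potentials that have a Cauchy summand.

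\begin{theorem}\label{thm:cauchy}
Let $V_x=U_x+\lambda\xi_x$, where $\lambda>0$, the $\xi_x$ are i.i.d.\ standard Cauchy variables, and the $U_x$ are i.i.d.\ with any law, independent of $\xi$. Let $\sigma_U$ be the conductivity of $\Delta+U$. For all $E\in\R$ and $\eta,t>0$,
$$\sigma(E,\eta)\le\sigma_U(E,\eta+\lambda),\qquad M(t)\le\frac{4d}{\lambda}\,t .$$
\end{theorem}

For $U=0$, the first inequality says that the conductivity never exceeds its Drude approximation.

Call the law of $V_0$ \emph{regular} if it has a density $\rho$ of bounded variation which vanishes outside a bounded interval $[v_-,v_+]$ and is bounded away from zero on compact subsets of $(v_-,v_+)$. The uniform law on any interval, however short, is regular. The almost sure spectrum is then $S=[v_--2d,\,v_++2d]$.

\begin{theorem}\label{thm:sigma}
Suppose that the law of $V_0$ is regular. For every $\kappa>0$ there is $C$ such that $\sigma(E,\eta)\le C\eta^{-\kappa}$ for all $E\in S$ and $0<\eta\le1$.
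\end{theorem}

\begin{theorem}\label{thm:main}
Suppose that the law of $V_0$ is regular. For every $\kappa>0$ there is $C$ such that $M(t)\le Ct^{1+\kappa}$ for $t\ge1$. Moreover, almost surely,
$$\sum_x|x|^2|e^{-itH}(x,0)|^2=O(t^{1+\kappa})\qquad(t\to\infty).$$
\end{theorem}

\section{The Cauchy model}\label{sec:cauchy}
All three theorems rest on the following deterministic formula.

\begin{proposition}\label{prop:one}
Fix a site $x$. There are $F_0\in\R$, $\alpha\in\mathbb C$ and $\gamma\ge0$, not depending on $\zeta_x$, such that
$$F=F_0+\Im(\alpha g)-\gamma|g|^2,\qquad|\alpha|\le2s .$$
In particular, $\partial F/\partial\Gamma_x\ge\Re(\alpha g^2)$.
\end{proposition}

\begin{proof}
Write $\sqrt g\,u=a+ib$ with real vectors $a,b$. By \eqref{eq:schur}, $A=A^{(x)}+Y$, where $Y=\Im(guu^T)=ab^T+ba^T$. We expand \eqref{eq:F} in $Y$.

Since $J_k$ is antisymmetric, $a^TJ_ka=b^TJ_kb=0$. The quadratic term is therefore
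$$\sum_k\tr(YJ_kYJ_k^T)=-2\sum_k(a^TJ_kb)^2=-\frac{|g|^2}2\sum_k|u^*J_ku|^2 .$$

The linear term is $\Im(\alpha g)$ with $\alpha=2u^TBu$, where $B=\sum_kJ_kA^{(x)}J_k^T$ is real and positive semidefinite. Thus
$$|\alpha|\le2u^*Bu=2\sum_k\|\Gamma^{1/2}G^{(x)}J_ku\|^2 .$$
Let $\phi_k(w)$ be the $k$-th component of $(X_w-X_x)u_w$. It vanishes at $x$. Since $(\Delta+\zeta-E)u$ is supported at $x$, we have $(\Delta+\zeta-E)\phi_k=-J_ku$. Hence $\phi_k=-G^{(x)}J_ku$, and the last sum equals $s$.

Finally, $\partial g/\partial\Gamma_x=ig^2$, and $|g|$ decreases as $\Gamma_x$ grows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cauchy}]
Take $\zeta_x=U_x+\lambda\xi_x-i\eta$ and integrate over $\xi_x$ alone. By the Poisson formula, the mean of $g$ is its value at $\zeta_x=U_x-i(\eta+\lambda)$. The mean of $|g|^2$ is at least the squared modulus of this value. By Proposition~\ref{prop:one}, the mean of $F$ is at most the value of $F$ at that point.

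Treating the sites one after another, we get $\E F(V-i\eta)\le\E F(U-i(\eta+\lambda))$. The first claim follows as $n\to\infty$. By \eqref{eq:sum} for $\Delta+U$, we deduce $\int\sigma(E,\eta)\,dE\le\pi d/\lambda$. The second claim follows from \eqref{eq:M}.
\end{proof}

\section{The model with a bounded potential}\label{sec:bdd}
In this section $E$ and the $\zeta_x$ stay in a fixed bounded set, on which constants may depend.

\subsection{Anti-concentration}
Suppose that, given everything else, $V_x$ has a density bounded by $B$. Write $\Pp_x,\E_x$ for integration over $V_x$. An affine function of $V_x$ with complex slope $k$ has modulus less than $\theta|k|$ with probability at most $2B\theta$. Since also $\int\Im g\,dV_x=\pi$,
\begin{equation}\label{eq:weg}
\Pp_x(|g|>T)\le2B/T,\qquad\E_xA_{xx}\le\pi B .
\end{equation}
There is a weighted version as well. If $\phi$ is an affine function of $g$, then
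\begin{equation}\label{eq:wac}
\E_x\Big[A_{xx}\,\one\big\{|\phi|<\theta\sup_{V_x\in\R}|\phi|\big\}\Big]\le CB\theta .
\end{equation}
Indeed, under the probability measure $\pi^{-1}\Im g\,dV_x$ the point $g$ is uniform on a circle. Moreover $|a+be^{it}|\ge(|a|+|b|)\,|\sin\frac{t-t_0}2|$ for a suitable $t_0$.

\begin{lemma}\label{lem:prop}
Let $y,y'$ be at distance at most $r$, where $r\ge1$. Suppose that the potentials within distance $r+2$ of $y$ are independent, with densities bounded by $B$. Fix the other potentials and $\Gamma$. For every site $w$ and $0<\theta\le1/2$,
$$\Pp\big(|G_{wy'}|<\theta^{Cr}|G_{wy}|\big)\le CrB\theta .$$
The same holds on $\Z^d$ with $\Gamma\equiv\eta>0$.
\end{lemma}

\begin{proof}
Each inequality below fails with probability at most $CB\theta$, and we use $O(r)$ of them. By \eqref{eq:off} and \eqref{eq:weg}, $|\zeta_b-\Sigma_b|\le C/\theta$ for $b$ within distance $r+1$ of $y$. This remains true after any given set of sites has been deleted.

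Let $b\ne y,y'$ be such a site. By \eqref{eq:schur}, $(\zeta_b-\Sigma_b)G_{yy'}$ is affine in $V_b$ with slope $G^{(b)}_{yy'}$. Hence $|G_{yy'}|\ge c\theta^2|G^{(b)}_{yy'}|$. Take a shortest path from $y$ to $y'$ and delete its $O(r)$ outer neighbours one at a time. The path is then isolated, and the $(y,y')$ entry of its resolvent is $\pm1$ divided by a tridiagonal determinant of modulus at most $C^r$. Therefore $|G_{yy'}|\ge\theta^{Cr}$.

Now use \eqref{eq:schur} at $y$. We may assume $u_w\ne0$, since otherwise $G_{wy}=0$. The ratio
$$\frac{G_{wy'}}{G_{wy}}=u_{y'}+(\zeta_y-\Sigma_y)k,\qquad k=G^{(y)}_{wy'}/u_w,$$
is affine in $V_y$, so its modulus is at least $\theta|k|$. It follows that $|u_{y'}|\le C\theta^{-2}|G_{wy'}/G_{wy}|$. We conclude using $|u_{y'}|=|G_{yy'}/G_{yy}|\ge\theta|G_{yy'}|$.
\end{proof}

\subsection{Local comparisons}
For a set $\Lambda$, let $\partial\Lambda$ consist of the sites of $\Lambda$ within distance $2$ of its complement. Let $G^{[\Lambda]}$ be the resolvent obtained by setting $\zeta=-i$ on $\Lambda$. Define
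$$N_y=1+D_y(-i),\qquad
Z_\Lambda=1+\sum_{w\notin\Lambda}\Gamma_w|X_w-X_0|^2\sum_{b\in\Lambda}|G^{[\Lambda]}_{wb}|^2 .$$
Note that $Z_\Lambda$ does not depend on the values of $\zeta$ in $\Lambda$. For a single site, \eqref{eq:schur} gives
\begin{equation}\label{eq:conv}
G_{wy}=\big(1-(\zeta_y+i)G_{yy}\big)\,G^{[y]}_{wy}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $B,R\ge2$ and $\emptyset\ne\Lambda\subset[-R,R]^d$. Fix $\Gamma$ and the potential outside $\Lambda$. Suppose that each $V_b$, $b\in\partial\Lambda$, has density at most $B$ given all the other potentials. Then:
\begin{enumerate}
\item[(a)] for $y\in\Lambda\setminus\partial\Lambda$, $v\in\R$ and $r>0$, both $r\,\E D_y(v-ir)$ and $\E N_y$ are at most $(BR)^CZ_\Lambda$;
\item[(b)] $Z_\Lambda\le(BR)^C\sum_{y\in\partial\Lambda}\E N_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator of the sites at distance at most $1$ from $\Lambda^c$. Then
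\begin{equation}\label{eq:geo}
\chi G=G^{[\Lambda]}\chi+G^{[\Lambda]}TG,\qquad T=[\Delta,\chi]-\chi\one_\Lambda(\zeta+i).
\end{equation}
The matrix $T$ is supported on $\partial\Lambda\times\partial\Lambda$, and $\|T\|\le C$.

(a) Set $\zeta_y=v-ir$. For $w\notin\Lambda$, the $(w,y)$ entry of \eqref{eq:geo} and \eqref{eq:ward} give
$$r|G_{wy}|^2\le C\sum_{b\in\Lambda}|G^{[\Lambda]}_{wb}|^2\sum_{b\in\partial\Lambda}A_{bb}.$$
Use $|X_w-X_y|^2\le2|X_w-X_0|^2\one_{w\notin\Lambda}+CR^2$ and \eqref{eq:ward} again. This yields
\begin{equation}\label{eq:pt}
rD_y(v-ir)\le CR^2Z_\Lambda\Big(1+\sum_{b\in\partial\Lambda}A_{bb}\Big).
\end{equation}
Now apply \eqref{eq:weg}.

(b) The absorption equals $1$ on $\Lambda$, so $\|\one_\Lambda G^{[\Lambda]}\one_\Lambda\|\le1$. For $w\notin\Lambda$, column $w$ of \eqref{eq:geo} therefore gives $\|\one_\Lambda G^{[\Lambda]}e_w\|\le C\|\one_{\partial\Lambda}Ge_w\|$. By \eqref{eq:conv} and \eqref{eq:ward},
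$$Z_\Lambda\le CR^2\sum_{y\in\partial\Lambda}(1+|G_{yy}|^2)N_y .$$
By \eqref{eq:weg}, all these $|G_{yy}|$ are at most $4B|\Lambda|$ with probability at least $1/2$. Integrate over that event.
\end{proof}

\subsection{Resonators}
Fix $E_0$ in the interior of $S$, and fix $0<\kappa\le1/2$.

\begin{lemma}\label{lem:psi}
There are a potential $W$ on $\Z^d$ with values in a compact subset of $(v_-,v_+)$, a number $v_0\in(v_-,v_+)$, and a real function $\psi$ with $\psi(0)=1$, such that $\Delta+W-E_0$ is invertible and
$$(\Delta+W-E_0)\psi=(W_0-v_0)e_0 .$$
Moreover $|\psi(y)|\le Ce^{-c|y|}$, and for all neighbours $y\sim y'$,
\begin{equation}\label{eq:har}
|\psi(y')|\ge c(1+|y|)^{-C}|\psi(y)| .
\end{equation}
\end{lemma}

\begin{proof}
Choose $v\in(v_-,v_+)$ with $|E_0-v|\le2d$, and let $\delta>0$ be small.

\emph{Thin spectra on $\Z$} (after \cite{Av,DFG}). At energy $2\cos k$, the potential $\frac\delta2\one_{P\Z}$ has discriminant $2\cos Pk-\frac\delta2\sin(Pk)/\sin k$. So it has an open gap next to each point $2\cos(\pi j/P)$, $0<j<P$. Taking $P$ large and adding constants, we see that every energy lies outside the spectrum for some potential bounded by $\delta$. By compactness, there are finitely many such potentials for which each energy in $[-3,3]$ is at distance at least $c$ from one of their spectra.

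Concatenate one stretch of length $m$ from each of them, and extend periodically to a potential $q$. A Bloch eigenfunction $\phi$, normalized over a period, is $O(e^{-cm})$ in the middle of one of the stretches, by Combes--Thomas. The derivative of its eigenvalue in the Floquet phase is $\pm2\Im(\overline{\phi(j)}\phi(j+1))$, for any $j$. So the spectrum consists of $O(m)$ bands of length $O(e^{-cm})$.

\emph{A bound state in a gap.} For large $m$, the spectrum of $\Delta+\sum_jq(x_j)$ on $\Z^d$ has measure less than $\delta$. Adding a constant, we obtain $W'$ with $|W'-v|\le(d+1)\delta$ and $\Delta+W'-E_0$ invertible. The inverse has norm at least $1/((d+1)\delta)$, because $E_0$ is in the spectrum of $\Delta+v$. Its compression to a large box thus has an eigenvalue $\mu$ with $1/|\mu|\le(d+2)\delta$. Subtracting $1/\mu$ from $W'$ on this box destroys invertibility.

Make the subtraction one site at a time. Let $W$ be the potential just before invertibility first fails, and translate the next site to $0$. With $G^W=(\Delta+W-E_0)^{-1}$ we have $G^W_{00}=\mu$. Put $\psi=G^We_0/G^W_{00}$ and $v_0=W_0-1/G^W_{00}$. The decay of $\psi$ follows from Combes--Thomas.

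\emph{The bound \eqref{eq:har}.} Add to $W$ i.i.d.\ uniform variables, small enough to preserve the properties above, and redefine $\psi$ and $v_0$ by the same formulas. Apply Lemma~\ref{lem:prop} with $w=0$, $r=1$ and $\theta=\theta_0(1+|y|)^{-d-1}$, and let $\eta\downarrow0$. For small $\theta_0$, the failure probabilities over all pairs $y\sim y'$ sum to less than one.
\end{proof}

Let $\ell$ be a large parameter. From now on, $C$ and $c$ may depend on $\rho,d,E_0,W,\kappa$, and $C_\ell$ may also depend on $\ell$. We write $a\lesssim b$ for $a\le\ell^Cb$. Set
$$\eps=e^{-\ell},\qquad I=\{y:|\psi(y)|>\eps\},\qquad Q=[-R,R]^d,\qquad\Omega=[-2R,2R]^d,$$
where $R=\lceil C\ell\rceil$ is chosen so that $I\subset[-R/2,R/2]^d$. We view these as subsets of a torus with $n\ge10R$.

Choose $\delta_*\in(0,1)$ so that the $\delta_*$-neighbourhoods of $v_0$ and of all the $W_b$ lie in a compact subset of $(v_-,v_+)$. Put
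$$\delta_b=\delta_*\eps^2/\psi(b)^2\quad(b\in I),\qquad\delta_b=1\quad(b\notin I).$$
For large $\ell$, all $\delta_b\ge\eps^3$. By \eqref{eq:har},
\begin{equation}\label{eq:collar}
\delta_b\ge\ell^{-C(r+1)}\quad\text{if $b$ is within distance $r$ of $\partial I$.}
\end{equation}
In particular, $0$ is at distance at least $c\ell/\log\ell$ from $\partial I$.

Let $h(z)=(\delta_0-i(z-v_0))^{-\kappa}$. Fix a smooth cutoff $0\le\varphi\le1$, supported in $|v-v_0|\le\delta_*$ and equal to $1$ for $|v-v_0|\le\delta_*/2$. Let $\rho_\ell$ be the probability density proportional to $\varphi\Re h$. Its normalizing constant is bounded above and below uniformly in $\ell$.

\begin{lemma}\label{lem:flat}
For $\Im z>0$,
$$\Big|\int\frac{\rho_\ell(v)\,dv}{(v-z)^2}\Big|\le2\kappa\int\frac{\rho_\ell(v)\,dv}{|v-z|^2}+\frac C{1+|z|^2}.$$
\end{lemma}

\begin{proof}
If $|z-v_0|\le\delta_*/4$, removing the cutoff changes both integrals by $O(1)$. With $\Re h$ in place of $\rho_\ell$, they equal $\pi ih'(z)$ and $\pi\Re h(z)/\Im z$. We have $|h'(z)|\le\kappa|h(z)|/\Im z$ and $|h|\le\sqrt2\,\Re h$, which proves the claim in this case.

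Otherwise, split $\rho_\ell$ into a part supported in $|v-v_0|\le\delta_*/8$ and a compactly supported part with bounded $C^2$ norm. Each contributes $O((1+|z|^2)^{-1})$. For the second part and bounded $z$, this follows by integrating by parts twice.
\end{proof}

The \emph{resonator law} $\pi$ is the product measure on $\R^I$ under which $V_0$ has density $\rho_\ell$, and $V_b$ is uniform on $[W_b-\delta_b,W_b+\delta_b]$ for $b\ne0$.

\subsection{The marked model}
Let $q_0(V)=d\pi/d\rho^{\otimes I}$, and let $q_x$ be its translates. Each is a product of one-site functions of bounded variation. Let $p>0$ be sufficiently small in terms of $\ell$. Given the i.i.d.\ potential $V$, \emph{mark} the sites independently, the site $x$ with probability $pq_x(V)$. Write $\tau_x\in\{0,1\}$ for the marks. The pair $(V,\tau)$ is translation invariant in law, and the law of $V$ has not changed. For $K\ge1$ we take
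\begin{equation}\label{eq:range}
\Gamma_x=\eta(1+K\tau_x),\qquad(K+1)\eta\le\eps^3,\qquad|E-E_0|\le\eps^3 .
\end{equation}
Set $N=\E N_y$, which does not depend on $y$. No constant below depends on $n,p,K,\eta$ or $E$.

Let $\varrho$ be the density of $V_0$ given $\tau$ and the other potentials. It is proportional to $\rho$ times a factor $q_x$ for each marked $x\in-I$ and a factor $1-pq_x$ for each unmarked $x\in-I$. Let $\varrho_*$ be the normalized density without the unmarked factors. It belongs to a finite family of functions of bounded variation. By the product rule, there is a deterministic measure $\nu$ on $[v_-,v_+]$, of mass at most $C_\ell$, such that
\begin{equation}\label{eq:bv}
|d\varrho|\le\nu,\qquad|d(\varrho-\varrho_*)|\le p\nu .
\end{equation}
In particular $\varrho\le C_\ell$, and the same holds at every site.

For a function $f$ supported in $[v_-,v_+]$, and with $s,\Sigma$ taken at the site $0$, put
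$$\mathcal R(f)=s\,\Big|\int\frac{f(v)\,dv}{(v-i\Gamma_0-\Sigma)^2}\Big| .$$

\begin{lemma}\label{lem:crude}
Let $\mathcal M_k$ be the event that $\Omega$ contains at least $k$ marks, $k\in\{0,1,2\}$. For every random $f$ as above with $|df|\le\nu$,
$$\E[N_0;\mathcal M_k]\le C_\ell p^kN,\qquad\E[\mathcal R(f);\mathcal M_k]\le C_\ell p^kN\log(2/\eta).$$
\end{lemma}

\begin{proof}
If $|\Sigma|$ exceeds a large constant, then $\mathcal R(f)\le C_\ell N_0$. Otherwise $s\le CN_0$. In that case we integrate by parts and use
$$\frac1{|v-i\Gamma_0-\Sigma|}\le1+\int_{\Gamma_0}^2\frac{dr}{|v-ir-\Sigma|^2},$$
which follows from the triangle inequality. In both cases,
$$\mathcal R(f)\le C_\ell N_0+\int d\nu(v)\int_\eta^2D_0(v-ir)\,dr .$$
Condition on $\tau$ and on the potential outside $\Omega$. By Lemma~\ref{lem:local}(a), the conditional means of $N_0$ and $\mathcal R(f)$ are at most $C_\ell Z_\Omega$ and $C_\ell Z_\Omega\log(2/\eta)$.

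Given $V$ and the marks outside $\Omega$, the quantity $Z_\Omega$ is fixed and $\mathcal M_k$ has probability at most $C_\ell p^k$. Finally $\E Z_\Omega\le C_\ell N$, by Lemma~\ref{lem:local}(b).
\end{proof}

We introduce three auxiliary laws.
\begin{itemize}
\item $\Pp^0$ is obtained by erasing the marks in $\Omega$. Under it, the potentials in $Q$ are i.i.d.\ and independent of everything else.
\item $\Pp^\pi$ is obtained from $\Pp^0$ by resampling the potential in $I$ from $\pi$ and marking $0$.
\item $\Pp^*$ is the same as $\Pp^\pi$, except that $V_0$ is uniform on $[v_0-\delta_0,v_0+\delta_0]$.
\end{itemize}
The three laws agree outside $I$. On $\mathcal M_1^c$, the law $\Pp$ has density in $[1/2,1]$ with respect to $\Pp^0$. Together with Lemma~\ref{lem:crude}, this gives, for small $p$,
\begin{equation}\label{eq:N}
\E^0N_y\le2N\quad\text{for all }y,\qquad N\le2\E^0N_0 .
\end{equation}
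On the event that $0$ is the only mark in $\Omega$, the law $\Pp$ has density in $[p/2,p]$ with respect to $\Pp^\pi$.

The next lemma says that a tuned resonator is strongly coupled to every site of its boundary.

\begin{lemma}\label{lem:emit}
Fix $a>0$. There is $C$ such that, for large $\ell$, every $y\in\partial I$ and every configuration outside $Q$,
$$\Pp^*\big(|G^{[y]}_{y0}|<T\ \big|\ \text{outside }Q\big)\le\ell^{-a},\qquad T=\eps^{-1}e^{-C\log^3\ell}.$$
\end{lemma}

\begin{proof}
Constants in this proof may depend on $a$. Let $I^+$ be $I$ together with its neighbours. The density of $V_b$ is at most $C/\delta_b$. By \eqref{eq:off} and \eqref{eq:weg}, outside an event of probability $\ell^{-a}/3$,
$$|G^{(0)}_{bb'}|\lesssim(\delta_b\delta_{b'})^{-1/2}\qquad(b,b'\in I^+).$$
Let $\phi=(\Delta+\zeta-E)(\one_I\psi)$, which is supported in $I^+$. By Lemma~\ref{lem:psi} and \eqref{eq:range}, $\phi$ is the sum of $[\Delta,\one_I]\psi$ and a function bounded by $3\delta_b|\psi(b)|\one_I(b)$. Using \eqref{eq:collar}, we get $|\phi_b|\lesssim\eps\delta_b^{1/2}$.

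The vector $u$ of \eqref{eq:schur} at the site $0$ equals $\one_I\psi-G^{(0)}\phi$. Hence $|u_b|\lesssim\eps\delta_b^{-1/2}$ on $I^+$. Since $(\Delta+\zeta-E)u=e_0/G_{00}$, symmetry gives
$$|1/G_{00}|=|\phi^Tu|\lesssim\eps^2 .$$
The bound on $u$ also shows that $(\Delta+W-E_0)(\one_Iu)$ is a multiple of $e_0$ plus a vector of norm $\lesssim\eps$. This operator has a bounded inverse on $\ell^2(\Z^d)$, so $\one_Iu$ is a multiple of $\psi$ plus a vector of norm $\lesssim\eps$. As $u_0=\psi(0)=1$, we obtain $|u-\psi|\le\ell^{C_1}\eps$ on $I$, for some $C_1>0$.

Let $\Lambda$ be the ball of radius $r=\lceil C_2\log\ell\rceil$ around $y$. It does not contain $0$, so $\one_\Lambda\psi=G^W[\Delta,\one_\Lambda]\psi$. By Combes--Thomas,
$$\eps<|\psi(y)|\le Cr^de^{-cr}\max\{|\psi(b)|:\operatorname{dist}(b,y)\le r+1\}.$$
For $C_2$ large, there is therefore a deterministic site $y_1\in I$, within distance $r+1$ of $y$, with $|\psi(y_1)|\ge2\ell^{C_1}\eps$. Then $|G_{0y_1}|=|G_{00}u_{y_1}|\gtrsim\eps^{-1}$.

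By \eqref{eq:collar}, the densities within distance $r+3$ of $y_1$ are at most $e^{C\log^2\ell}$. Lemma~\ref{lem:prop} gives $|G_{0y}|\ge e^{-C\log^3\ell}|G_{0y_1}|$, outside an event of probability $\ell^{-a}/3$. Outside a third such event, $|G_{yy}|\lesssim1$. We conclude by \eqref{eq:conv}.
\end{proof}

\begin{proposition}\label{prop:gain}
For $\ell$ large and $p$ small in terms of $\ell$, under \eqref{eq:range},
$$\E^\pi N_0\lesssim N,\qquad N\le e^{-\kappa\ell}\,\E^\pi D_0+\ell^C .$$
\end{proposition}

\begin{proof}
Lemma~\ref{lem:local} with $\Lambda=Q$, together with \eqref{eq:N}, gives
\begin{equation}\label{eq:ZQ}
\E^\pi N_0\lesssim\E^0Z_Q\lesssim N .
\end{equation}
The same lemma with $\Lambda=I$, together with \eqref{eq:collar}, gives
$$N\le2\E^0N_0\lesssim\E^0Z_I=\E^*Z_I\lesssim\sum_{y\in\partial I}\E^*N_y .$$
Fix $y\in\partial I$ with $N\lesssim\E^*N_y$.

Let $\theta=\ell^{-a}$, take $T$ from Lemma~\ref{lem:emit}, and set $\mathcal B=\{|G^{[y]}_{y0}|<\theta T\}$. We show that $\mathcal B$ carries at most half of $\E^*N_y$. By \eqref{eq:pt},
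$$N_y\lesssim Z_Q\Big(1+\sum_{b\in\partial Q}\Im G^{[y]}_{bb}\Big).$$
As $V_b$ varies, $G^{[y]}_{y0}$ is an affine function of $G^{[y]}_{bb}$. If the supremum of its modulus is at least $T$, we apply \eqref{eq:wac}. Otherwise we apply \eqref{eq:weg}. In both cases,
$$\E_b\big[\Im G^{[y]}_{bb};\mathcal B\big]\le C\theta+C\,\Pp_b\big(|G^{[y]}_{y0}|<T\big).$$
Since $Z_Q$ depends only on the configuration outside $Q$, Lemma~\ref{lem:emit} and \eqref{eq:ZQ} give $\E^*[N_y;\mathcal B]\lesssim\theta N$. The implied power of $\ell$ does not depend on $a$. Fixing $a$ large, we obtain
\begin{equation}\label{eq:good}
N\lesssim\E^*[N_y;\mathcal B^c].
\end{equation}

Now use \eqref{eq:schur} at $y$, so that $G_{w0}=G^{(y)}_{w0}+gu_wu_0$. For two values $V_y,V_y'$ we have $|g-g'|=|V_y-V_y'||gg'|$, and $|g|,|g'|\ge c/|i+\Sigma_y|$. The variance of $g$ is therefore at least $c\delta_y^2|i+\Sigma_y|^{-4}$. Hence
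$$\E_y|G_{w0}|^2\ge c\,\delta_y^2\,|G^{[y]}_{wy}|^2|G^{[y]}_{y0}|^2 .$$
Multiply by $\Gamma_w|X_w-X_0|^2$, sum over $w\ne y$, and use \eqref{eq:ward}. We find
$$\E_yD_0\ge c\,\delta_y^2\,|G^{[y]}_{y0}|^2\,(N_y-CR^2).$$
With \eqref{eq:good} and \eqref{eq:collar}, this gives
$$N\le\eps^2e^{C\log^3\ell}\,\E^*D_0+\ell^C .$$
Finally, $\rho_\ell\ge c\delta_0^{-\kappa}$ on $[v_0-\delta_0,v_0+\delta_0]$, so $\E^\pi D_0\ge c\eps^{2-2\kappa}\E^*D_0$. The result follows because $\eps^{2\kappa}=e^{-2\kappa\ell}$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
Keep $E_0$ and $\kappa$ as above, and fix $\ell$ large. Let $\eta_0$ be small in terms of $\ell$, and set
$$L=\log(2/\eta_0),\qquad p=L^{-2},\qquad K=L^4,\qquad\eta_1=\eps^3/(K+1).$$
For $|E-E_0|\le\eps^3$ and $\eta_0\le\eta\le\eta_1$, let $\Phi(\eta)=n^{-d}\E F$ in the marked model. By translation invariance,
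\begin{equation}\label{eq:low}
\Phi(\eta)=\E[\Gamma_0D_0]\ge\tfrac12Kp\,\eta\,\E^\pi D_0 .
\end{equation}

The law of $(V,\tau)$ does not depend on $\eta$, so $\Phi'(\eta)=\E[(1+K\tau_0)\,\partial F/\partial\Gamma_0]$. Apply Proposition~\ref{prop:one}, and integrate over $V_0$ given $\tau$ and the other potentials. This gives
$$-\Phi'(\eta)\le2\,\E\mathcal R(\varrho)+2K\,\E[\tau_0\mathcal R(\varrho)].$$
When $0$ is the only mark in $\Omega$, we have $\varrho_*=\rho_\ell$. If $\tau_0=1$ and there is another mark in $\Omega$, then $\mathcal M_2$ holds. So \eqref{eq:bv} and Lemma~\ref{lem:crude} give
$$\E\mathcal R(\varrho)\le C_\ell LN,\qquad
\E[\tau_0\mathcal R(\varrho)]\le p\,\E^\pi\mathcal R(\rho_\ell)+C_\ell p^2LN .$$
Lemma~\ref{lem:flat}, with $z=\Sigma+i\Gamma_0$, gives $\E^\pi\mathcal R(\rho_\ell)\le2\kappa\E^\pi D_0+C\E^\pi N_0$. Combining these bounds with Proposition~\ref{prop:gain},
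$$-\Phi'(\eta)\le Kp\Big(4\kappa\,\E^\pi D_0+\big(\ell^C+C_\ell/L\big)N\Big)\le Kp\big(5\kappa\,\E^\pi D_0+C_\ell\big).$$
Here $\ell$ is chosen first, so that $(\ell^C+1)e^{-\kappa\ell}\le\kappa$, and then $\eta_0$, so that $C_\ell/L\le1$. By \eqref{eq:low},
$$-\Phi'(\eta)\le\frac{10\kappa}{\eta}\Phi(\eta)+C_\ell L^2 .$$
Integrate from $\eta_0$ to $\eta_1$ and use \eqref{eq:F} at $\eta_1$. We get $\eta_0^{10\kappa}\Phi(\eta_0)\le\Phi(\eta_1)+C_\ell L^2\le C_\ell L^8$. By \eqref{eq:comp}, letting $n\to\infty$,
$$\sigma(E,\eta_0)\le C_\ell L^{16}\eta_0^{-10\kappa}\qquad(|E-E_0|\le\eps^3).$$
Since $\kappa$ is arbitrary and $\sigma\le2d/\eta^2$, a finite covering proves the theorem on every compact subset of the interior of $S$.

Near the ends of $S$ we use band edge localization (\cite[Section 7]{St}, \cite[Chapter 11]{AW}). For a bounded, compactly supported density, it provides $s\in(0,1)$ and $\delta,c,C>0$ such that
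$$\E|(H-E-i\eta)^{-1}(x,0)|^s\le Ce^{-c|x|}$$
for all $x$, all $\eta>0$, and all $E\in S$ within $\delta$ of an endpoint. Since $\eta|(H-E-i\eta)^{-1}(x,0)|\le1$, the conductivity is bounded at these energies for $\eta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound on $M(t)$ follows from \eqref{eq:MS} and Theorem~\ref{thm:sigma}.

For the almost sure bound, let $Y(t)=(e^{itH}X_ke^{-itH}e_0)_{k\le d}$ on $\Z^d$. The quantity to be estimated is $\|Y(t)\|^2$. The path $Y$ is Lipschitz with a deterministic constant, and $\E\|Y(t)-Y(t')\|^2=M(|t-t'|)$ because $\mathcal T$ is a trace. Each interval $[0,k]$ with integer $k\le2^j$ is a union of dyadic intervals, at most one of each length. Hence
$$\E\max_{k\le2^j}\|Y(k)\|^2\le(j+1)\sum_{i=0}^j2^{j-i}M(2^i)\le C(j+1)^22^{j(1+\kappa/2)}.$$
Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

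\section{Conclusion and Future Directions}
We have shown that the transport exponent of the Anderson model with a regular law is at most the diffusive one, in all dimensions and at all disorders. We prove no lower bound on $M(t)$, so the full quantum diffusion conjecture is not settled here.

We expect that the factor $t^\kappa$ in Theorem~\ref{thm:main} can be removed, as it is for Cauchy potentials. It comes from Lemma~\ref{lem:flat}: a resonator of finite size makes the phase of $g^2$ only approximately uniform. It would also be interesting to treat Gaussian potentials, which require local comparisons without a bound on $V$, and Bernoulli potentials, for which one-site anti-concentration is not available.

\end{document}
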